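# The limit distribution of the maximum likelihood estimator in monotone single-index models with many covariates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the estimator that maximizes the likelihood jointly over an index and an unsmoothed monotone link. The setting covers the incidence of a mixture cure model, Cosslett's estimator for binary choice, and monotone single-index least squares. We find its limit distribution when the covariates are Gaussian and their number $d$ lies between $n^{1/3+\epsilon}$ and $n^{1-\epsilon}$. Contrasts of the index are $\sqrt n$-consistent and asymptotically normal, with variance $\kappa\approx2.54$ times the semiparametric bound. The likelihood ratio statistic divided by $d$ converges to $\lambda\approx5.08$, where Wilks' theorem would give $1$. Neither constant depends on the link, the covariance matrix, the noise, the latency or the censoring. The proof compares the likelihood with a spherical spin glass and shows that an equally spaced staircase is an asymptotically best-fitting link.

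## 1. Introduction

In many survival studies some subjects never experience the event. A mixture cure model treats separately the probability of being susceptible (the incidence) and the event time of the susceptible subjects (the latency). Amico, Van Keilegom and Legrand [2] replaced the usual logistic incidence by a single-index model. Musta and Yuen [16] required the link to be monotone, so that the signs of the coefficients keep their meaning. They proved consistency of a smoothed profile likelihood estimator, observed that it beats an unsmoothed version in simulations, and left rates and limit distributions open.

A monotone link can be estimated without any tuning parameter, by maximizing the likelihood over the link and the index together. The behaviour of this estimator is an old question even when the response is fully observed. For binary choice it was introduced by Cosslett [9], who proved consistency. The rate $n^{1/3}$ was obtained in [15] for current status regression and in [3] for least squares. Balabdaoui and Groeneboom [4] record that, after some thirty years, it was not known whether the index estimator is $\sqrt n$-consistent or what its limit distribution is. The $\sqrt n$ theory in [5, 11] concerns different estimators, defined by score equations.

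In this paper we answer both questions for Gaussian covariates of dimension $n^{1/3+\epsilon}\le d\le n^{1-\epsilon}$. The estimator is $\sqrt n$-consistent and asymptotically normal, and its efficiency is always $1/\kappa\approx39\%$, although $d/n\to0$. We also obtain the first-order limits of the likelihood ratio statistic and of the least squares prediction error. The loss is caused by the roughness of the fitted link: for bounded links, a bound on the second derivative restores full efficiency.

We do not treat fixed $d$ or non-Gaussian covariates. In the cure model, the latency is estimated in a preliminary step, and its covariates and the censoring time are assumed independent of the incidence covariates.

Section 2 gives the models, Section 3 the estimator and related work, and Section 4 the results. All proofs are in the Appendix.

## 2. Model description

We observe $n$ independent copies of $(X,O)$, where $X\in\mathbb R^d$. The outcome $O$ depends on $X$ through $\varphi_0(U)$, where $U=\gamma_0^TX$ and the link $\varphi_0$ is non-decreasing. We write $l(O,p)$ for the log-likelihood when the link takes the value $p$.

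**(C) Mixture cure model.** Here $O=(Y,\Delta,Z)$, with $Y=\min(T,T_c)$ and $\Delta=1\{T\le T_c\}$. The event time $T\in[0,\infty]$ and the censoring time $T_c<\infty$ are independent given $(X,Z)$, and $P(T\le t\mid X,Z)=\varphi_0(U)F_u(t\mid Z)$. The latency $F_u$ is a proper distribution function, for instance from a Cox model. Up to terms free of $p$,
$$l(O,p)=\Delta\log p+(1-\Delta)\log\{1-pF_u(Y\mid Z)\}.$$
Put $G=F_u(T_c\mid Z)$. The case $G\equiv1$ is the binary choice model.

**(R) Regression.** Here $O=Y=\varphi_0(U)+\varepsilon$ and $l(O,p)=-(Y-p)^2/(2\sigma_\varepsilon^2)$.

We make the following assumptions.

- **(A1)** $X\sim N(0,\Sigma)$ with $\Sigma$ non-singular and $\gamma_0^T\Sigma\gamma_0=1$. The quantities $d,\Sigma,\gamma_0$ may depend on $n$. The law of $(U,O)$ does not.
- **(A2)** $\varphi_0$ is not constant. In (C), $\log\{\varphi_0/(1-\varphi_0)\}$ is Lipschitz. In (R), $\varphi_0$ is Lipschitz.
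- **(A3)** In (C), $(Z,T_c)$ is independent of $X$ and $P(\Delta=1)>0$. In (R), $\varepsilon$ is independent of $X$, with mean $0$, variance $\sigma_\varepsilon^2>0$ and $Ee^{c|\varepsilon|}<\infty$ for some $c>0$.

Let $\eta=l'(O,\varphi_0(U))$, where the derivative is in $p$. In (C), $\Delta$ is Bernoulli with mean $\varphi_0(U)G$ given $(X,Z,T_c)$. A direct computation gives, in both models,
$$E[\eta\mid X]=0,\qquad E[\eta^2\mid X]=-E[l''(O,\varphi_0(U))\mid X]=w(U).\tag{1}$$
Here $w=\sigma_\varepsilon^{-2}$ in (R), and $w(u)=E[G/\{\varphi_0(u)(1-\varphi_0(u)G)\}]$ in (C). By (A2), $\log w$ is Lipschitz. Define
$$I=E[w(U)\varphi_0'(U)^2]\in(0,\infty).$$
If $h^T\Sigma\gamma_0=0$, the score $\eta\varphi_0'(U)h^TX$ is orthogonal to all functions of $(U,O)$, and hence to the scores for the link and the latency. So for a contrast $v^T\gamma$ with $v^T\gamma_0=0$, the semiparametric variance bound is $v^T\Sigma^{-1}v/I$. In (R), this is the bound for normal errors.

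## 3. Estimation method

Let $J$ be a closed interval containing the range of $\varphi_0$, with $J\subset[0,1]$ in (C). The choices $J=[0,1]$ in (C) and $J=\mathbb R$ in (R) are allowed, so no truncation is required. Let $\mathcal M$ be the class of non-decreasing functions $\mathbb R\to J$. We study
$$(\hat\gamma_n,\hat\varphi_n)\in\mathop{\rm arg\,max}_{\gamma\ne0,\ \varphi\in\mathcal M}\ \sum_{i=1}^nl\big(O_i,\varphi(\gamma^TX_i)\big).\tag{2}$$
Away from the fitted indices, $\hat\varphi_n$ is any monotone extension that stays between the extreme fitted values. Only the direction of $\hat\gamma_n$ matters, and computing it does not require $\Sigma$. To state the results we scale it so that $\hat\gamma_n^T\Sigma\hat\gamma_n=1$. Let $LR_n$ be twice the difference between the maximum in (2) and the maximum under $\gamma=\gamma_0$.

In (C), an unknown $F_u$ is replaced in (2) by an estimator satisfying the following condition.

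- **(A4)** $\hat F_u$ takes values in $[0,1]$, is computed from $(O_i)_{i\le n}$ only, and satisfies $n^{-1}\sum_i(1-\Delta_i)(\hat F_u-F_u)^2(Y_i\mid Z_i)=O_P(n^{-2/3})$.

By (A3), $O$ follows a cure model with constant incidence. For a Cox latency one can therefore use the $\sqrt n$-consistent estimator of [14], under the conditions given there.

The maximizer in (2) is not unique. We call a rule for choosing it *equivariant* if, for every invertible matrix $A$, replacing each $X_i$ by $AX_i$ replaces the direction of $\hat\gamma_n$ by that of $A^{-T}\hat\gamma_n$, in law. One such rule draws from $N(0,(\sum_iX_iX_i^T)^{-1})$ conditioned on being a maximizer. The set of maximizers has non-empty interior, because breaking ties among the $\gamma^TX_i$ cannot reduce the profile likelihood.

### 3.1. Comparison with related work

For growing $d$, the rate $n^{1/3}$ is obtained in [10] for a sparse monotone single-index algorithm. Asymptotic normality when $d/n$ has a positive limit is proved in [18] for a multi-step estimator that is different from (2). For logistic regression with Gaussian covariates, [19, 21] show that the variance of the maximum likelihood estimator is inflated when $d/n$ has a positive limit. That effect disappears as $d/n\to0$, whereas ours does not. We take from [21] the use of rotation invariance to pass from norms to contrasts.

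The connection between Rademacher averages and spin glasses is discussed in [1]. We use the ground state formula of Chen and Sen [6] and Jagannath and Tobasco [13], and the interpolation method of [7]. Our extremal problem for links has a short-range attraction and a long-range repulsion, a combination known to produce periodic patterns [12]. We solve it by a linear programming bound in the manner of Cohn and Kumar [8].

## 4. Asymptotic properties

We first explain where the constants come from. Take $\Sigma$ to be the identity, and put $N=d-1$ and $r=(N/n)^{1/2}$. Write
$$\gamma=(1-\rho^2)^{1/2}\gamma_0+\rho\sigma,\qquad D_\sigma=\varphi(\gamma^TX)-\varphi_0(U),\tag{3}$$
where $\sigma$ is a unit vector orthogonal to $\gamma_0$. For fixed $(\rho,\varphi)$ define $\xi$ by
$$\xi(\sigma^T\sigma')=r^{-2}E[w(U)D_\sigma D_{\sigma'}].\tag{4}$$
A Hermite expansion given $U$ shows that $\xi$ is a power series with non-negative coefficients. For any such series, let $H_\xi$ be a centred Gaussian process on the unit sphere of $\mathbb R^N$ with covariance $N\xi(\sigma^T\sigma')$, and put
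$$\mathcal E_N(\xi)=N^{-1}E\sup_\sigma H_\xi(\sigma).$$
As a function of $\sigma$, the centred log-likelihood behaves like $H_\xi(\sigma)-N\xi(1)/2$. The estimator should therefore maximize $2\mathcal E_N(\xi)-\xi(1)$ over $(\rho,\varphi)$.

For a smooth link, $\xi$ is nearly affine, and the classical theory results. A staircase link fits the truth less well, but it makes $H_\xi$ rough and raises its maximum. For steps of width $a\rho$, the function $\xi'(1-s)$ becomes proportional to
$$\theta_a(s)=\sum_{j\in\mathbb Z}e^{-4\pi^2j^2s/a^2}=a\sum_{j\in\mathbb Z}g_{2s}(ja),$$
where $g_v$ is the $N(0,v)$ density. Keeping only $j=0$ in the last sum leads to the optimal width $a=\sqrt{12}$ and to $\lambda\approx9/\sqrt\pi$, $\kappa\approx\lambda/2$. The staircase has about $\sqrt{n/d}$ steps. This is negligible compared with $d$ when $d\gg n^{1/3}$, which explains our last assumption.

- **(A5)** $n^{1/3+\epsilon}\le d\le n^{1-\epsilon}$ for some $\epsilon>0$.

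The first proposition defines the constants exactly.

**Proposition 4.1.** *There exist $t_*\in(0.9996,1)$ and $s_*\in(0,1)$, with $3t_*/s_*\in(8.9,9.1)$, for which the following holds. Put $\theta=\theta_{\sqrt{12t_*}}$, let $\psi(s)$ be the multiple of $|\theta'(s\wedge s_*)|^{-1/2}$ with $\int_0^1ds/\psi(s)=1$, and let*
$$S(t)=\int_0^{s_*}\psi'(s)\,\theta_{\sqrt{12t}}(s)\,ds .$$
*Then $\psi$ is non-decreasing and concave, $S''(t_*)<0$, and*
$$\theta(s_*)=(1-s_*)|\theta'(s_*)|,\qquad S(t_*)=(1+t_*)S'(t_*).\tag{5}$$
*The constants $\lambda=S'(t_*)$ and $\kappa=\lambda/(1+t_*)$ satisfy $5.077<\lambda<5.080$ and $2.538<\kappa<2.541$.*

The second proposition is used to show that no monotone link does better than the staircase. Let $K(u)=\int_0^{s_*}\psi'(s)g_{2s}(u)\,ds$, and write $\widehat f(\omega)=\int e^{-i\omega u}f(u)\,du$.

**Proposition 4.2.** *For every $t$ near $t_*$ there is an even, continuous, integrable function $K_t\ge K$ such that $(1+\omega^2)\widehat K_t(\omega)$ is bounded and*
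$$\widehat K_t(0)=S(t)-tS'(t),\qquad \omega^2\widehat K_t(\omega)\le S'(t)\quad\text{for all }\omega .$$

**Theorem 4.3.** *Suppose that (A1)–(A5) hold. In models (C) and (R), for any choice of maximizer,*
$$\frac{nI}{d}\,(\hat\gamma_n-\gamma_0)^T\Sigma(\hat\gamma_n-\gamma_0)\xrightarrow{P}\kappa,\qquad\frac{LR_n}{d}\xrightarrow{P}\lambda .$$
*If the choice is equivariant, then for any deterministic $v_n\ne0$ with $v_n^T\gamma_0=0$,*
$$\Big(\frac{nI}{v_n^T\Sigma^{-1}v_n}\Big)^{1/2}v_n^T\hat\gamma_n\xrightarrow{d}N(0,\kappa).$$

Since $\lambda$ and $\kappa$ are limits, they do not depend on the solution chosen in Proposition 4.1. The contrasts in the theorem describe the ratios of coefficients. Indeed, $\hat\gamma_{nj}/\hat\gamma_{n1}-\gamma_{0j}/\gamma_{01}=v^T\hat\gamma_n/\hat\gamma_{n1}$ for $v=e_j-(\gamma_{0j}/\gamma_{01})e_1$.

**Corollary 4.4.** *In model (R), under the same assumptions and with $Q_X$ the law of $X$,*
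$$\frac{n}{d\sigma_\varepsilon^2}\int\{\hat\varphi_n(\hat\gamma_n^Tx)-\varphi_0(\gamma_0^Tx)\}^2dQ_X(x)\xrightarrow{P}\lambda,\qquad\frac{n}{d\sigma_\varepsilon^2}\int(\hat\varphi_n-\varphi_0)^2g_1\xrightarrow{P}\lambda-\kappa .$$

The last result shows that the semiparametric bound is attainable in the same range of dimensions.

**Proposition 4.5.** *Suppose that (A1)–(A5) hold and that $J$ is compact, with $J\subset(0,1)$ in (C). Restrict (2) to links whose derivative is Lipschitz with a fixed constant, and suppose that $\varphi_0$ is such a link. Then Theorem 4.3 holds with $\kappa$ and $\lambda$ replaced by $1$.*

## Appendix A. Technical lemmas and proofs

### A.1. Ground states and the constants

Call $\psi$ *admissible* if it is continuous, non-negative, non-decreasing and concave on $[0,1]$. We use the following result ([6, Theorem 1]; in this form, [13, Section 1.2]). If $\xi$ is a polynomial with non-negative coefficients, then $\mathcal E_N(\xi)$ converges to
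$$\mathcal E(\xi)=\frac12\min_{\psi\text{ admissible}}\Big\{\xi'(0)\psi(1)+\int_0^1\xi''(1-s)\psi(s)\,ds+\int_0^1\frac{ds}{\psi(s)}\Big\}.\tag{6}$$
In those papers the linear term is a deterministic field of squared strength $\xi'(0)$. This is equivalent, by rotation invariance and the law of large numbers. The constant term of $\xi$ plays no role.

**Lemma A.1.** *Let $\Xi$ be the set of power series with non-negative coefficients such that $\xi'(1-s)\le s^{-1/2}$ on $(0,1]$. On $\Xi$, $\mathcal E_N$ converges uniformly to a limit $\mathcal E$ that is continuous under coefficientwise convergence. The following hold on $\Xi$ and, by homogeneity, on its positive multiples.*

*(i) If $\psi$ is admissible and $\psi(0)=0$, then $\mathcal E(\xi)^2\le\int_0^1\psi'(s)\xi'(1-s)\,ds\int_0^1ds/\psi(s)$.*

*(ii) If $\xi'(0)>0$ and $\xi'(q_1)=q_1\xi''(q_1)$ with $0<q_1<1$, then $\mathcal E(\xi)\ge q_1\xi''(q_1)^{1/2}+\int_{q_1}^1\xi''(q)^{1/2}dq$.*

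*Proof.* Write $\xi=\sum_jc_jq^j$ and let $\xi_k$ be its truncation at degree $k$. We have $\sum_{j>k}c_j\le C\{\xi(1)-\xi(1-1/k)\}\le Ck^{-1/2}$. So the increments of $H_{\xi-\xi_k}$ have variance at most $CN\min(k^{-1/2},|\sigma-\sigma'|)$. Jensen's inequality and Dudley's bound give
$$0\le\mathcal E_N(\xi)-\mathcal E_N(\xi_k)\le\mathcal E_N(\xi-\xi_k)\le Ck^{-1/4}(\log k)^{1/2}.$$
For fixed $k$, $\mathcal E_N(\xi_k)$ is Lipschitz in $(\sqrt{c_j})_{1\le j\le k}$, uniformly in $N$. Together with (6), this gives the uniform convergence and the continuity.

For (i), integrate by parts in (6) for $\xi_k$, optimize over multiples of $\psi$, and let $k\to\infty$.

For (ii), let $b_k=\inf_{0<q\le q_1}\xi_k'(q)/q$. On $[0,q_1]$, the function $\psi(1-q)$ is a mixture of indicators of intervals starting at $0$. Hence
$$\xi_k'(0)\psi(1)+\int_0^{q_1}\xi_k''(q)\psi(1-q)\,dq\ge b_k\int_0^{q_1}\psi(1-q)\,dq .$$
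By (6) and the inequality of arithmetic and geometric means, $\mathcal E(\xi_k)\ge q_1\sqrt{b_k}+\int_{q_1}^1\sqrt{\xi_k''}$. Finally $b_k\to\inf_{q\le q_1}\xi'(q)/q$, which equals $\xi''(q_1)$ because $\xi'$ is convex. ∎

*Proof of Proposition 4.1.* The form of $\psi$ is suggested by [6, Proposition 2].

*Step 1: existence and concavity.* Put $v=a^2/(4s)$, $h_0(v)=\sum_{j\in\mathbb Z}e^{-j^2v}$ and $h(v)=\sum_{j\in\mathbb Z}(1-2j^2v)e^{-j^2v}$. Then
$$\theta_a(s)=(v/\pi)^{1/2}h_0(v),\qquad-2s\theta_a'(s)=a\,\partial_a\theta_a(s)=(v/\pi)^{1/2}h(v).$$
With $z=j^2v$, the terms of $vh'$ and of $-v(vh')'$ are $z(2z-3)e^{-z}$ and $z(2z^2-7z+3)e^{-z}$. Using $e^{-8.9}<1.364\cdot10^{-4}$, we get for all $v\ge8.9$
$$1<h_0<1.0003,\quad0.9954<h<1,\quad0<vh'<0.036,\quad0<-v(vh')'<0.241 .$$

For $\alpha\in[8.9,9.1]$ set $s_*=h(\alpha)/\{h(\alpha)+2h_0(\alpha)\}\in(0.332,1/3)$ and $t_*=\alpha s_*/3$. Then the first equation in (5) holds. On $(0,s_*)$ we have $v>\alpha$ and $\psi\propto s^{3/4}h(v)^{-1/2}$. The function $\chi=s\psi'/\psi=3/4+vh'/(2h)$ lies in $(0.75,0.769)$ and satisfies $s\,d\chi/ds<0.122$. Therefore
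$$s^2\psi''/\psi=s\,d\chi/ds+\chi^2-\chi<0.122-0.177<0,$$
so $\psi$ is admissible. Moreover, $s^{1/4}\psi'(s)\propto\chi h^{-1/2}$ varies on $(0,s_*)$ by a factor less than $1.03$.

The ratio $2t_*S'(t_*)/S(t_*)$ is a weighted average of $h/h_0$, so it lies in $(0.995,1)$. On the other hand, $2t_*/(1+t_*)$ is below $0.995$ at $\alpha=8.9$ and above $1$ at $\alpha=9.1$. The two are therefore equal for some $\alpha\in(8.9,9.1)$. This is the second equation in (5). Fix the corresponding $t_*,s_*,\psi$.

*Step 2: estimates for $K$.* Let $t$ be near $t_*$ and $a=\sqrt{12t}$, and now write $\alpha=a^2/(4s_*)\in(8.9,9.1)$. Substituting $\mu=s_*/s$ gives
$$k(u):=\frac{K(au)}{K(0)}=\int_1^\infty e^{-\alpha u^2\mu}\varpi(\mu)\,d\mu,\qquad0.97\le4\mu^{5/4}\varpi(\mu)\le1.03,\tag{7}$$
where $\varpi$ is a probability density. For $i\le4$ and $z^2\ge3$, the Hermite polynomials satisfy $0<H_i(z)\le(2z)^i$. So for $u\ge2/3$ we have $(-1)^ik^{(i)}(u)>0$ for $i\le4$. Using $\mu^{7/4}\le e^{7(\mu-1)/4}$, we also get
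$$|k^{(i)}(u)|\le0.26\,\frac{(17.8u)^ie^{-8.9u^2}}{8.9u^2-1.75},\qquad\sum_{j\ge1}j^2|k^{(i)}(j)|\le5\cdot10^{-6}\cdot18^i\qquad(i\le3).\tag{8}$$
Let $m_0=\sum_{j\in\mathbb Z}k(j)$, $m_1=2\sum_{j\ge1}j|k'(j)|$ and $m=m_0-m_1$. Then $m_1\le1.8\cdot10^{-4}$ and $0.9998<m\le1$, since $k(j)+jk'(j)<0$ for $j\ge1$. From $S(t)=a\sum_jK(ja)$ we obtain
$$S(t)=aK(0)m_0,\qquad S'(t)=6K(0)m/a.\tag{9}$$
By (8), $|a\,dm/da|<0.004<m$, so $S''(t_*)<0$. At $t_*$, (5) and (9) give $(1-t_*)/(1+t_*)=m_1/m_0$. Hence $0.9996<t_*<1$.

*Step 3: the values.* With $a=\sqrt{12t_*}$, let
$$\xi_*(q)=q+\sum_{j\ne0}\frac{a^2}{4\pi^2j^2}\,e^{-4\pi^2j^2(1-q)/a^2}.$$
Then $\xi_*'(1-s)=\theta(s)$ and $\xi_*(1)=1+t_*$. Let $\psi_0(s)=|\theta'(s\wedge s_*)|^{-1/2}$. Integration by parts and (5) show that both $\int\psi_0'\theta$ and $\int1/\psi_0$ equal
$$(1-s_*)|\theta'(s_*)|^{1/2}+\int_0^{s_*}|\theta'|^{1/2}.$$
So the two bounds of Lemma A.1 coincide, and
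$$\mathcal E(\xi_*)^2=S(t_*)=\lambda(1+t_*).\tag{10}$$

To evaluate this, let $c=a/\sqrt{4\pi}$ and $\xi^0(q)=2c(1-\sqrt{1-q})$. Since $\theta(s)\ge cs^{-1/2}$, parts (i) and (ii) with $q_1=2/3$ give $S(t_*)\ge\mathcal E(\xi^0)^2\ge6\sqrt3\,c$. Since $\theta(s)\le1.0003\,cs^{-1/2}$ for $s\le1/3$, part (i) with the function $(s\wedge\frac13)^{3/4}$ gives $\mathcal E(\xi_*)^2\le1.0003\cdot6\sqrt3\,c$. Thus $\lambda$ lies between $1$ and $1.0003$ times $(9/\sqrt\pi)\cdot2\sqrt{t_*}/(1+t_*)$. The stated bounds follow from $9/\sqrt\pi=5.0777\ldots$ ∎

*Proof of Proposition 4.2.* Keep the notation of Step 2. For $0\le z\le1$ let
$$Q(z)=\sum_{j\ge1}j\{k(j-z)-k(j+z)\}-m_1z .$$
Define
$$k_1(u)=k(u)-Q\big((1-|u|)_+\big),\qquad\tilde k(u)=m(1-|u|)_+^3+k_1(u),\qquad K_t(u)=K(0)\tilde k(u/a).$$
For $u=1-z\in[0,1]$ the term $k(u)$ cancels, and
$$k_1(u)=m_1z-\sum_{j\ge2}jk(j-z)+\sum_{j\ge1}jk(j+z).\tag{11}$$
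It follows that $k_1(0)=1-m$, that $k_1'(0+)=0$, and, by (8), that $|k_1''|\le0.005$ on $[0,1]$. Also $Q(0)=Q'(0)=Q''(0)=0$. Hence $k_1\in C^2(\mathbb R)$.

*Step 1: $\tilde k\ge k$.* There is equality for $u\ge1$. For $z\le1/3$, (8) gives
$$Q'''(z)\le|k'''(2/3)|+3\sum_{j\ge1}j|k'''(j)|<3.8+0.1 .$$
So $Q(z)\le\frac23z^3\le mz^3$, which settles $2/3\le u\le1$.

For $0\le u\le2/3$ we have $\tilde k(u)\ge(1-u)^3-0.0025u^2$. With $b=8.9u^2$, (7) gives
$$1-k(u)\ge0.97\{\Gamma(3/4)b^{1/4}-b/3\}\ge2.05\sqrt u-2.88u^2,\qquad k(u)\le0.26\,e^{-b}/b .$$
The first bound settles $u\le0.4$, where $3u+u^3\le2\sqrt u$. The second gives $k\le0.045<0.063\le\tilde k$ on $[0.4,0.6]$, and $k\le0.004<0.035\le\tilde k$ on $[0.6,2/3]$.

*Step 2: the Fourier transform.* By (11), $\sum_{j\in\mathbb Z}jk_1(j-z)=m_1z$ on $[0,1]$, and by oddness on $[-1,1]$. Subtracting the identity at $z-1$ from the identity at $z$, we obtain
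$$\sum_jk_1(j-z)=m_1,\qquad\sum_j(j-z)k_1(j-z)=0 .$$
Therefore $\widehat k_1(0)=m_1$, and $\omega^4\widehat k_1(\omega)$ vanishes together with its derivative on $2\pi\mathbb Z$.

Now $\omega^4\widehat k_1$ is the transform of the finite signed measure $k_1''''$. We bound separately its parts on $0<|u|<1$ (using (11)), at $|u|=1$, and on $|u|>1$:
$$\int u^2\,d|k_1''''|\le2\sum_{j\ge1}\{(2j+1)+2j+(j+1)^2\}|k'''(j)|<0.6 .$$
Taylor's formula gives $|\omega^4\widehat k_1(\omega)|\le0.3\,{\rm dist}(\omega,2\pi\mathbb Z)^2\le3\sin^2(\omega/2)$. Adding the transform of the cubic term,
$$\omega^2\widehat{\tilde k}(\omega)=6m-\omega^{-2}\{24m\sin^2(\omega/2)-\omega^4\widehat k_1(\omega)\}\le6m,\qquad\widehat{\tilde k}(0)=\frac m2+m_1=m_0-\frac m2 .$$
The first expression is bounded. By (9), these are the required statements about $K_t$. ∎

### A.2. Localization

By a linear change of variables we take $\Sigma$ to be the identity and $|\gamma|=1$. Let $\zeta=n^{1/3}/N$. By (A5), both $r$ and $\zeta$ are bounded by negative powers of $n$. We write $a\lesssim b$ if $a\le n^{o(1)}b$, uniformly in the parameters and, for random quantities, with probability tending to one. The norm $\|\cdot\|$ is that of $L_2(P)$; links are evaluated at $U$. We drop the subscript of $D_\sigma$.

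We first modify the model so that its ingredients are bounded by $n^{o(1)}$.

- Make $\varphi_0$ constant on each side of $[-2\sqrt{\log n},2\sqrt{\log n}]$, keeping it continuous, and change $w$ accordingly. With probability tending to one all $U_i$ lie in this interval, and then the data are unchanged.
- In (R), intersect $J$ with $[-\log^2n,\log^2n]$. With probability tending to one this interval contains all fitted values. Truncate the errors at $\log^2n$, and then restore their mean and variance. This changes the centred criterion $\sigma_\varepsilon^{-2}\sum_i(\varepsilon_iD_i-D_i^2/2)$ by $o_P(1)$, uniformly.
- In (C), let $\epsilon_n=\min_u\min\{\varphi_0(u),1-\varphi_0(u)\}$, so that $1/\epsilon_n\lesssim1$. As in [17], replace $\log$ on $[0,\epsilon_n]$ by its second-order Taylor polynomial at $\epsilon_n$. This can only increase $l$, and it leaves $l$ unchanged on the range of $\varphi_0$.

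From now on $\varphi_0,w,J,\mathcal M,l$ denote the modified objects. Identity (1) still holds. The functions $\varphi_0$ and $\log w$ are Lipschitz uniformly in $n$, and on every compact set they eventually equal the original ones. The length of $J$, the derivatives $l'$ and $l''$, and the Lipschitz constant of $l''$ are all $\lesssim1$. Finally, $E[l''(O,p)\mid X]\le-c_n$ on $J$, with $1/c_n\lesssim1$. In (C) this follows from $l''\le-\Delta$, and in (R) $c_n=\sigma_\varepsilon^{-2}$.

Let
$$L_n(\gamma,\varphi)=\sum_i\{l(O_i,\varphi(\gamma^TX_i))-l(O_i,\varphi_0(U_i))\},$$
and let $\hat L_n$ be the same difference for the criterion actually maximized in (2). The mixed derivative of the modified $l$ in $p$ and $F_u$ is $\lesssim1$. So (A4) and the Cauchy–Schwarz inequality give
$$\hat L_n-L_n\lesssim1+n^{2/3}(\mathbb P_nD^2)^{1/2}.\tag{12}$$
The same bound holds for $|\hat L_n-L_n|$ if $\varphi$ takes its values in the range of $\varphi_0$.

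**Lemma A.2.** *Let $\mathcal F$ be a class of functions with $|f|\le B$ and $\|f\|\le s$. Suppose that its $u$-entropy in $L_2(\mathbb P_n)$ is at most $H+H_1/u$ for every sample, where $H\ge n^{1/3}$. Then*
$$E\sup_{\mathcal F}|n(\mathbb P_n-P)f|\le C(s\sqrt{nH}+BH+H_1n^{1/3}).$$

*Proof.* Let $M$ be the expected supremum of the symmetrized sum, and $\hat s^2=\sup\mathbb P_nf^2$. Dudley's bound and $\sqrt{nH_1\hat s}\le n^{2/3}\hat s+H_1n^{1/3}$ give $M\le C(\sqrt{nH}\,E\hat s+H_1n^{1/3})$. The contraction inequality gives $E\hat s^2\le s^2+8BM/n$. Solving for $M$ proves the lemma. ∎

The vectors $\gamma$ induce at most $(Cn)^{2d}$ weak orderings of the sample. For each ordering, the monotone vectors have $u$-entropy at most $C|J|/u$ [20, Theorem 2.7.5]. Every class used below is a Lipschitz transformation, with constant $\lesssim1$, of one or two functions $\varphi(\gamma^Tx)$. For such classes,
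$$E\sup|n(\mathbb P_n-P)f|\lesssim nsr+BN+n^{1/3}.\tag{13}$$
If $\gamma=\gamma_0$ is fixed and $B\lesssim1$, we may take $H=n^{1/3}$, and the bound becomes $sn^{2/3}+n^{1/3}$.

Put $\delta=r^{1/8}$. For $\varphi\in\mathcal M$, let $\bar\varphi$ be the pointwise median of $\varphi_0-\delta$, $\varphi$ and $\varphi_0+\delta$. Then $\bar\varphi\in\mathcal M$.

**Lemma A.3.** *There is $R\lesssim r$ with $R/r\to\infty$ such that, with probability tending to one, $\hat L_n(\gamma,\varphi)\ge0$ implies $|\gamma-\gamma_0|\le R$ and $\|\varphi-\varphi_0\|\le R$. Uniformly under these two bounds, the right side of (12) is $o_P(N)$, even after multiplication by $n^{o(1)}$, and*
$$L_n(\gamma,\varphi)\le L_n(\gamma,\bar\varphi)-\tfrac12c_nn\|\varphi-\bar\varphi\|^2+o_P(N).\tag{14}$$

*Proof.* Apply (13) and Markov's inequality on $O(\log n)$ dyadic ranges of $\|D\|$. Uniformly in $(\gamma,\varphi)$,
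$$n^{-1}|L_n-EL_n|+|(\mathbb P_n-P)D^2|\lesssim r\|D\|+r^2 .$$
We have $EL_n\le-c_nn\|D\|^2/2$ and $n^{-1/3}\le r$. So by (12), $\hat L_n\ge0$ implies $\|D\|\lesssim r$. When $\|D\|\lesssim r$, the right side of (12) is $\lesssim n^{2/3}r=N\zeta^{1/2}$.

Next, $E[DX]=c_\varphi\gamma-c_{\varphi_0}\gamma_0$, where $c_\varphi=E[U\varphi(U)]\ge0$ and $c_{\varphi_0}$ is bounded away from zero. Bessel's inequality gives $|\gamma-\gamma_0|\le C\|D\|$. Since $\varphi_0$ is Lipschitz, also $\|\varphi-\varphi_0\|\le C\|D\|$. This gives $R$.

For (14) we need two counting bounds. With probability tending to one, every submatrix formed by $k$ of the $X_i$ has squared operator norm at most $C(d+k\log n)$, simultaneously for all $k$. This follows from the Gaussian tail bound for the norm and a union bound. If $k$ observations satisfy $|(\gamma-\gamma_0)^TX_i|>r^{3/4}$, then $kr^{3/2}\le CR^2(d+k\log n)$. Hence
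$$\sup_{|\gamma-\gamma_0|\le2R}\#\{i:|(\gamma-\gamma_0)^TX_i|>r^{3/4}\}\lesssim Nr^{1/2}.\tag{15}$$
Define $\tau>0$ by $g_1(\tau)=r^{3/2}$. For $|u|\ge\tau$, the interval $[u-r^{3/4},u+r^{3/4}]$ has probability at most $Cr^{9/4}$. Chernoff's bound, applied to a partition of $\mathbb R$ into intervals of that probability, shows that each such interval contains $\lesssim nr^{9/4}=Nr^{1/4}$ of the $U_i$. So, uniformly in $|u|\ge\tau$ and $\gamma$,
$$\#\{i:u\text{ lies between }U_i\text{ and }\gamma^TX_i\}\lesssim Nr^{1/4}.\tag{16}$$

Suppose that $|\varphi-\varphi_0|>\delta$ at a point of $[-\tau,\tau]$. By monotonicity, $|\varphi-\varphi_0|>\delta/2$ on an adjacent interval of length $c\delta$. Then $R^2\ge c\delta^3r^{3/2}=cr^{15/8}$, which is false for large $n$. Thus $\Psi_i(u)=l(O_i,\varphi(u))-l(O_i,\bar\varphi(u))$ vanishes on $[-\tau,\tau]$. Its increments are $\lesssim$ those of $\varphi+\bar\varphi$. Integrating (16) against $d(\varphi+\bar\varphi)$ gives
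$$\sum_i|\Psi_i(\gamma^TX_i)-\Psi_i(U_i)|\lesssim Nr^{1/4}.$$
By the bound for fixed $\gamma$, the sum $\sum_i\Psi_i(U_i)$ differs from its mean by $\lesssim N\zeta^{1/2}$. That mean is at most $-c_nn\|\varphi-\bar\varphi\|^2/2$, by strong concavity and because $\bar\varphi$ lies between $\varphi_0$ and $\varphi$. ∎

### A.3. Gaussian approximation

Let $\Theta_n$ be the set of pairs $(\rho,\varphi)\in[0,R]\times\mathcal M$ with $\|\varphi-\varphi_0\|\le R$ and $\sup|\varphi-\varphi_0|\le\delta$. With $\gamma$ and $\xi$ as in (3) and (4), put
$$V_n(\rho,\varphi)=2\mathcal E_N(\xi)-\xi(1).$$

**Lemma A.4.** *For any deterministic non-empty sets $A_n\subset\Theta_n$,*
$$\frac2N\sup_{(\rho,\varphi)\in A_n}\ \sup_\sigma L_n(\gamma,\varphi)=\sup_{A_n}V_n+o_P(1).$$

*Proof. Step 1: quadratic expansion.* Let $\bar D$ be $D$ truncated at $\pm2\delta$. On $\Theta_n$ we have $\bar D=D$ unless $|(\gamma-\gamma_0)^TX|>r^{3/4}$. So $\|D-\bar D\|$ is smaller than any power of $1/n$. By (15), replacing $D$ by $\bar D$ changes $L_n$ by $\lesssim Nr^{1/2}$.

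The remainder $l(O,\varphi_0+\bar D)-l(O,\varphi_0)-\eta\bar D$ has supremum $\lesssim\delta^2$ and norm $\lesssim\delta r$. By (1), its mean is $-r^2\xi(1)/2$ up to an error $\lesssim\delta r^2$. Hence (13) gives, uniformly,
$$L_n=\sum_i\eta_i\bar D_i-N\xi(1)/2+o_P(N).\tag{17}$$

*Step 2: discretization.* Choose a net in $A_n$ with mesh $n^{-10}$ in $\rho$ and $\zeta r$ in $\varphi$, and include a point that maximizes $V_n$ up to $o(1)$. By [20, Theorem 2.7.5], its log-cardinality is $\lesssim1/(\zeta r)=N\zeta^{1/2}$. Choose also an $n^{-10}$-net of the sphere. The product of the two nets has log-cardinality $O(N\log n)$.

A given number lies between $\gamma^TX$ and $\gamma'^TX$ with probability at most $C|\gamma-\gamma'|$. Therefore
$$\|\varphi(\gamma^TX)-\varphi(\gamma'^TX)\|^2\lesssim|\gamma-\gamma'|.\tag{18}$$
So every $\bar D$ is within distance $\lesssim\zeta r$ of one from the net. By (13), restricting (17) to the net changes its supremum by $\lesssim N(\zeta+\delta)$.

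*Step 3: interpolation.* Index the product net by $j$, and put $x_i=(\eta_i\bar D_{ij})_j$. These vectors are centred, with $\max_j|x_{ij}|\lesssim\delta$ and $\max_jE|x_{ij}|^3\lesssim\delta r^2$. Let $\mathcal G$ be a centred Gaussian vector with the covariance of $\sum_ix_i$, independent of the data. With $\beta=\log^2n$, the function
$$F(z)=\beta^{-1}\log\sum_j\exp\{\beta(z_j-N\xi_j(1)/2)\}$$
is within $o(N)$ of the corresponding maximum. Let $\Phi=\phi(F/N)$, where $\phi$ has three bounded derivatives. Differentiation and Hölder's inequality give
$$|\nabla^3\Phi(z)[x,x',x'']|\le C\beta^2N^{-1}\sum_j\partial_jF(z)\,(|x_j|^3+|x_j'|^3+|x_j''|^3).$$
The weights $\partial_jF$ are non-negative and sum to one.

Put $Z_t=\sqrt t\sum_ix_i+\sqrt{1-t}\,\mathcal G$, and let $x_i'$ be independent copies of $x_i$. Gaussian integration by parts gives
$$\frac{d}{dt}E\Phi(Z_t)=\frac12\sum_iE\{t^{-1/2}\nabla\Phi(Z_t)[x_i]-\nabla^2\Phi(Z_t)[x_i',x_i']\}.$$
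Expand the $i$th term around $Z_t-\sqrt t\,x_i$, which is independent of $(x_i,x_i')$. The first-order term has mean zero, and the second-order terms cancel. Since $\beta\max_j|x_{ij}|\to0$, the weights $\partial_jF$ along the segment are at most twice those at its starting point. The derivative is therefore $\lesssim nN^{-1}\delta r^2=\delta$. This bound is uniform over translates of $\phi$. It thus suffices to prove the lemma with $\mathcal G$ in place of $\sum_ix_i$.

*Step 4: concentration.* In the Gaussian vector, $\bar D$ may be replaced by $D$ at a cost $o_P(1)$. For each pair $(\rho,\varphi)$ we then have the process $H_\xi$ on the net of the sphere. By (18) and Dudley's bound, its expected maximum is $N\mathcal E_N(\xi)+o(1)$. Its variance is $N\xi(1)\lesssim N$. By Gaussian concentration and a union bound over the pairs, all these maxima are within $\lesssim(N\cdot N\zeta^{1/2})^{1/2}=N\zeta^{1/4}$ of their means. ∎

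### A.4. The covariance of a monotone link

For $(\rho,\varphi)\in\Theta_n$ put $f=\varphi-\varphi_0$ and
$$x=I\rho^2/r^2,\qquad y=E[w(U)f(U)^2]/r^2 .$$

**Lemma A.5.** *Uniformly on $\Theta_n$, we have $\xi(1)=(1+o(1))(x+y)$ and $\xi'(1-s)\le Cs^{-1/2}(x+y)$. With $\psi$ from Proposition 4.1 and for each $t$ near $t_*$,*
$$\int_0^1\psi'(s)\xi'(1-s)\,ds\le S(t)x+S'(t)(y-tx)+o(x+y).$$

*Proof.* The case $\rho=0$ is trivial, so let $\rho>0$.

*Step 1: the variance.* Put $U_\gamma=\gamma^TX$. We can write $U=(1-\rho^2)^{1/2}U_\gamma-\rho W$, with $W$ standard normal and independent of $U_\gamma$. By dominated convergence,
$$D=f(U_\gamma)+\rho\varphi_0'(U_\gamma)W+o(\rho)$$
in $L_2$ with weight $w(U)$. The remainder does not involve $f$. With weight $w(U_\gamma)$, the main term has squared norm $r^2\{y+x+o(x)\}$. On $|U_\gamma|\le1/\rho$, the two weights differ by a factor at most $\exp\{C\rho(1+|W|)\}$. The complement contributes $o(\rho^2)$, because $w(u)\le Ce^{C|u|}$. This proves the first claim.

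*Step 2: a kernel bound.* Let $\sigma^T\sigma'=1-s$. Then $U_\gamma-U_{\gamma'}\sim N(0,2\rho^2s)$ is independent of $(U,M)$, where $M=(U_\gamma+U_{\gamma'})/2\sim N(0,v)$ and $v=1-\rho^2s/2$. The derivative of a bivariate normal orthant probability with respect to the covariance is the density at the corner. Writing $\varphi$ as a mixture of indicators and conditioning on $U$, we get
$$r^2\xi'(1-s)=\rho^2\iint g_{2\rho^2s}(z)\,g_v(\bar u)\,E[w(U)\mid M=\bar u]\,d\varphi(u)\,d\varphi(u'),$$
where $z=u-u'$ and $\bar u=(u+u')/2$.

Given $M=\bar u$, the variable $U$ is normal, with mean within $\rho^2|\bar u|$ of $\bar u$ and variance at most $\rho^2$. The region $|\bar u|>1/\rho$ therefore contributes at most $C|J|^2s^{-1/2}e^{-1/(3\rho^2)}\le C\rho^3s^{-1/2}$. On the remaining region, with $b=(wg_1)^{1/2}$,
$$g_v(\bar u)E[w(U)\mid M=\bar u]\le b(u)b(u')\,e^{C\rho+C|z|+z^2/8}\le b(u)b(u')\,e^{C'\rho+z^2/(4\rho)} .$$
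Define $\tilde\rho$ by $\tilde\rho^{-2}=\rho^{-2}-\rho^{-1}$, and let $d\nu=b\,d\varphi$. Monotonicity makes $\nu$ a finite *positive* measure, and we obtain
$$r^2\xi'(1-s)\le(1+C\rho)\,\tilde\rho\iint g_{2s}\Big(\frac{u-u'}{\tilde\rho}\Big)\,d\nu(u)\,d\nu(u')+C\rho^3s^{-1/2}.\tag{19}$$

*Step 3: Parseval's identity.* In the sense of distributions, $\nu=b_1+(bf)'$, where $b_1=b\varphi_0'-b'f$. We have $\int(bf)^2=r^2y$. Since $|f|\le\delta$, the function $b_1$ converges in $L_2(\mathbb R)$, uniformly on $\Theta_n$, to a fixed function of squared norm $I$.

Let $\mathsf k$ be even, continuous and integrable, with $(1+\omega^2)\widehat{\mathsf k}$ bounded. Then
$$\begin{aligned}\frac{\tilde\rho}{r^2}\iint\mathsf k\Big(\frac{u-u'}{\tilde\rho}\Big)d\nu\,d\nu&=\frac{\tilde\rho^2}{2\pi r^2}\int\widehat{\mathsf k}(\tilde\rho\omega)\,\big|\widehat b_1(\omega)+i\omega\widehat{bf}(\omega)\big|^2d\omega\\&\le\widehat{\mathsf k}(0)\,x+\sup_\omega\{\omega^2\widehat{\mathsf k}(\omega)\}\,y+o(x+y).\end{aligned}\tag{20}$$
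For the term in $|\widehat b_1|^2$ we used dominated convergence. The cross term is $o(\sqrt{xy})$, because $\tilde\rho\omega\,\widehat{\mathsf k}(\tilde\rho\omega)\widehat b_1(\omega)\to0$ in $L_2$, again by dominated convergence.

For the second claim, use $g_{2s}\le s^{-1/2}g_2$ in (19) and take $\mathsf k=g_2$. For the third, integrate (19) against $\psi'(s)\,ds$, noting that $\int\psi's^{-1/2}ds<\infty$. The resulting kernel is $K$, which is at most $K_t$. Now apply (20) with $\mathsf k=K_t$ and use Proposition 4.2. ∎

### A.5. Proofs of the main results

*Proof of Theorem 4.3. Step 1: upper bound.* Lemmas A.1(i) and A.5 give, uniformly on $\Theta_n$ and for each $t$ near $t_*$,
$$V_n\le2\{S(t)x+S'(t)(y-tx)\}^{1/2}-x-y+o(1+x+y).\tag{21}$$
At $t=t_*$, the expression in braces equals $\lambda(x+y)$ by (5). Hence
$$V_n\le\lambda-(\sqrt{x+y}-\sqrt\lambda)^2+o(1+x+y),$$
and $\limsup_n\sup_{\Theta_n}V_n\le\lambda$.

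Suppose that $V_n\to\lambda$ along some sequence of pairs. Then $x+y\to\lambda$. Let $(x,y)$ be a limit point. By (21), the expression in braces is at least $\lambda^2$ for all $t$ near $t_*$, with equality at $t_*$. Its derivative $S''(t_*)(y-t_*x)$ must vanish. So $y=t_*x$, and $(x,y)=(\kappa,\lambda-\kappa)$. Consequently, for every $\epsilon'>0$,
$$\limsup_n\ \sup\{V_n:\ |x-\kappa|+|y-\lambda+\kappa|\ge\epsilon'\}<\lambda.\tag{22}$$

*Step 2: lower bound.* Let $\rho=r\sqrt{\kappa/I}$ and $a=\sqrt{12t_*}$. Define the sawtooth function $\varsigma$ by letting $u+\varsigma(u)$ be the point of $a\mathbb Z$ nearest to $u$. The staircase $\varphi(u)=\varphi_0(u+\rho\varsigma(u/\rho))$ takes values in the range of $\varphi_0$, and $(\rho,\varphi)\in\Theta_n$ for large $n$. With $W=\sigma^TX$, dominated convergence gives
$$D/\rho=\varphi_0'(U)\big\{W+\varsigma\big((1-\rho^2)^{1/2}U/\rho+W\big)\big\}+o(1)$$
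in $L_2$ with weight $w(U)$. By the Riemann–Lebesgue lemma, in the limit the phase $(1-\rho^2)^{1/2}U/\rho$ is uniform modulo $a$ and independent of $U$. The function $\varsigma$ has mean zero, and its $j$th Fourier coefficient has modulus $a/(2\pi|j|)$. Therefore $\xi\to\kappa\xi_*$ on $[0,1]$, and hence coefficientwise. By Lemmas A.1 and A.5 and by (10),
$$V_n(\rho,\varphi)\to2\{\kappa\lambda(1+t_*)\}^{1/2}-\kappa(1+t_*)=\lambda .$$
Lemma A.4 and (12) now give $2\hat L_n(\hat\gamma_n,\hat\varphi_n)/N\ge\lambda-o_P(1)$.

*Step 3: the two limits.* Since $\hat L_n(\hat\gamma_n,\hat\varphi_n)\ge0$, Lemma A.3 applies. Write $\hat\gamma_n$ as in (3) with $(\hat\rho,\hat\sigma)$, and let $\bar\varphi_n$ be the clipped version of $\hat\varphi_n$. With probability tending to one, $(\hat\rho,\bar\varphi_n)\in\Theta_n$. By (12), (14), Lemma A.4 and Step 1,
$$\frac2N\hat L_n(\hat\gamma_n,\hat\varphi_n)+\frac{c_n}{r^2}\|\hat\varphi_n-\bar\varphi_n\|^2\le\frac2NL_n(\hat\gamma_n,\bar\varphi_n)+o_P(1)\le\lambda+o_P(1).\tag{23}$$
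In view of Step 2, both normalized likelihoods in (23) converge to $\lambda$ in probability.

Apply Lemma A.4 to the set in (22). It shows that the values $(x,y)$ of $(\hat\rho,\bar\varphi_n)$ converge in probability to $(\kappa,\lambda-\kappa)$. Since $|\hat\gamma_n-\gamma_0|=\hat\rho(1+o_P(1))$, the first limit follows.

Under $\gamma=\gamma_0$, the maximum of $\hat L_n$ is non-negative. It is also at most $o_P(N)$, by Lemmas A.3 and A.4, because $V_n\le0$ when $\rho=0$. Hence $LR_n/d\to\lambda$ in probability.

*Step 4: asymptotic normality.* The law of the original data is invariant under orthogonal maps of the $X_i$ that fix $\gamma_0$, and such maps do not affect $\hat F_u$. For an equivariant rule, $\hat\sigma$ is therefore uniform on the sphere. (On the event $\hat\rho=0$, choose it uniformly.) So $\sqrt N\,v_n^T\hat\sigma/|v_n|$ converges in law to $N(0,1)$. Finally, $v_n^T\hat\gamma_n=\hat\rho\,v_n^T\hat\sigma$ and $\hat\rho\sqrt{nI/N}\to\sqrt\kappa$ in probability. In the original coordinates, $|v_n|^2$ becomes $v_n^T\Sigma^{-1}v_n$. ∎

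*Proof of Corollary 4.4.* In (R) we have $c_n=w=\sigma_\varepsilon^{-2}$, so (23) gives $\|\hat\varphi_n-\bar\varphi_n\|=o_P(r)$. The modification of $\varphi_0$ in Section A.2 has norm $O(1/n)$. The two quantities in the corollary therefore equal $\xi(1)+o_P(1)$ and $y+o_P(1)$, evaluated at $(\hat\rho,\bar\varphi_n)$. By Lemma A.5 and Step 3, they converge to $\lambda$ and $\lambda-\kappa$. ∎

*Proof of Proposition 4.5.* For such $J$ we can leave $\varphi_0$ unmodified in Section A.2. Let $A_n\subset\Theta_n$ consist of the pairs $(\rho,\bar\varphi)$ with $\varphi$ in the restricted class and $\|\varphi-\varphi_0\|\le R$. These links have uniformly bounded derivatives. By the Arzelà–Ascoli theorem, $\varphi'\to\varphi_0'$ on compact sets, uniformly over these links. Since $|\bar\varphi'-\varphi_0'|\le|\varphi'-\varphi_0'|$ almost everywhere,
$$\xi'(1)=r^{-2}\rho^2E[w(U)\bar\varphi'(\gamma^TX)^2]=(1+o(1))x .$$
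The Sudakov–Fernique inequality gives $\mathcal E_N(\xi)\le\xi'(1)^{1/2}$. So $V_n\le2\sqrt x-x-y+o(1+x+y)$ on $A_n$. The function $2\sqrt x-x-y$ has its unique maximum $1$ at $(1,0)$. The choice $\varphi=\varphi_0$, $\rho=r/\sqrt I$ gives $\xi(q)\to q$ and $V_n\to1$. Steps 3 and 4 of the proof of Theorem 4.3 now apply with $A_n$ in place of $\Theta_n$. ∎
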